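\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cJ{\mathcal J}
\newcommand\cL{\mathcal L}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cP{\mathcal P}
\newcommand\cT{\mathcal T}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Finite-time blow-up for the anisotropic axisymmetric Navier--Stokes system with swirl}
\author{Claude}
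\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract:}
{\it When the horizontal viscosity vanishes, axisymmetric Navier--Stokes flows without swirl remain regular. We show that this fails in the presence of swirl: a smooth, compactly supported, axisymmetric force can drive the fluid from rest to an unbounded velocity in finite time.}

\vskip 0.4cm
\noindent{\bf R\'esum\'e:}
{\it Sans viscosit\'e horizontale, les \'ecoulements de Navier--Stokes axisym\'etriques sans swirl restent r\'eguliers. Ce n'est plus vrai avec swirl: une force axisym\'etrique, lisse et \`a support compact peut rendre la vitesse d'un fluide initialement au repos non born\'ee en temps fini.}

\section{Introduction}

An incompressible fluid filling $\R^3$, with horizontal viscosity $\nu_h$ and vertical viscosity $\nu_v$, obeys the system
$$
{\rm(NS)}\quad\left\{
\begin{array}{l}
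\partial_tu+(u\cdot\nabla)u-\nu_h(\partial_{x_1}^2+\partial_{x_2}^2)u-\nu_v\partial_z^2u=-\nabla\Pi+f,\\
\operatorname{div}u=0,\\
u_{|t=0}=u_0.
\end{array}\right.
$$
Here $x=(x_1,x_2,z)$, $u$ is the velocity, $\Pi$ the pressure and $f$ a given force.

When $\nu_h,\nu_v>0$, global weak solutions go back to J.~Leray \cite{L}, and local strong solutions to H.~Fujita and T.~Kato \cite{FK}. A solution which blows up under a smooth force was recently constructed by OpenAI \cite{OAI}; see also Z.~Lei and X.~Ren \cite{LR}. That construction uses oscillations which are not axisymmetric. For $\nu_h>0$ and $\nu_v=0$, we refer to J.-Y.~Chemin et al.\ \cite{CDGG} and M.~Paicu \cite{P}.

We are concerned with the case $\nu_h=0$, $\nu_v>0$. After rescaling, the system is
$$
{\rm(NS_v)}\quad\left\{
\begin{array}{l}
\partial_tu+(u\cdot\nabla)u-\partial_z^2u=-\nabla\Pi+f,\\
\operatorname{div}u=0,\\
u_{|t=0}=u_0.
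\end{array}\right.
$$

\begin{definition}
A vector field is axisymmetric if, in the cylindrical frame,
$$u=u^r(r,z)e_r+u^\theta(r,z)e_\theta+u^z(r,z)e_z.$$
The component $u^\theta$ is called the swirl.
\end{definition}

For an axisymmetric solution with $f=0$, the quantities $\Gamma=ru^\theta$ and $\omega^\theta=\partial_zu^r-\partial_ru^z$ satisfy
$$
(\partial_t+u\cdot\nabla-\partial_z^2)\Gamma=0,\qquad
(\partial_t+u\cdot\nabla-\partial_z^2)\frac{\omega^\theta}r=\frac{\partial_z(\Gamma^2)}{r^4}.
$$
Without swirl, $\omega^\theta/r$ is thus controlled by its initial value. This is the basis of the global results of M.~Ukhovskii and V.~Yudovich \cite{UY} and O.~Ladyzhenskaya \cite{La} for the classical system. H.~Abidi and M.~Paicu \cite{AP} proved that ${\rm(NS_v)}$ without swirl has a global solution when $\omega_0$ and $\omega_0/r$ lie in $L^{3/2,1}$, which is unique if also $\partial_r\omega_0\in L^{3/2,1}$. Extensions to magnetohydrodynamics, again without swirl, are given in \cite{JYZ,AGK}.

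With swirl, singularities of smooth axisymmetric flows are known for the Euler system. They were obtained by J.~Chen and T.~Hou \cite{CH} at a wall, by L.~Alp\"oge and T.~Buckmaster \cite{AB} in $\R^3$ with a smooth force, and by F.~Shao, D.~Wei and Z.~Zhang \cite{SWZ} in $\R^3$ without force. All of them lie away from the axis, where the equations resemble the two-dimensional Boussinesq system. C.~Cao and J.~Wu \cite{CW} showed that vertical dissipation makes the latter globally regular, so one does not expect these singularities to survive in ${\rm(NS_v)}$. Our main result is that a singularity can form on the axis.

\begin{theo}\label{main}
Let $\eta>0$. There exist $T>0$, $\beta\in(\frac12,\frac12+\eta)$, an axisymmetric force $f\in C_c^\infty((0,\infty)\times\R^3)$ and a smooth axisymmetric solution $(u,\Pi)$ of ${\rm(NS_v)}$ on $[0,T)\times\R^3$, with $u_0=0$ and support in $\{r\le\eta,\ |z|\le2\}$, such that:
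\begin{itemize}
\item[(i)] for $t$ close to $T$,
$$C^{-1}(T-t)^{-\beta}\le\|u^\theta(t)\|_{L^\infty}\le\|u(t)\|_{L^\infty}\le C(T-t)^{-\beta};$$
\item[(ii)] $u$ extends smoothly to $t=T$ outside the segment $\Sigma=\{r=0,\ |z|\le1\}$, and is unbounded near every point of $\{T\}\times\Sigma$;
\item[(iii)] for all $t<T$, we have $|ru^\theta|\le\eta$ and $|u|\le C(1+|\log r|)^C$.
\end{itemize}
\end{theo}

By the energy estimate for the difference of two solutions, every solution in $L^\infty_{loc}(H^3)$ with the same data coincides with $u$ before time $T$. Hence none of them is global.

\begin{remark}
A smooth compactly supported force without swirl only adds a harmless source to the equation for $\omega^\theta/r$ used in \cite{AP}. The singularity is therefore due to the swirl, even though the scale-invariant quantity $\|ru^\theta\|_{L^\infty}$ is arbitrarily small. To our knowledge this is the first blow-up of an axisymmetric solution of ${\rm(NS)}$ in $\R^3$, with smooth data and force, in which one of the viscosities is positive. We do not settle the case $f=0$, nor the axisymmetric problem with $\nu_h>0$, for which see \cite{CIV} and its references.
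\end{remark}

\begin{remark}
By (iii), $u$ stays bounded in every $L^q$ with $q<\infty$, and $r^\alpha u^\theta$ stays bounded for every $\alpha>0$. So the Ladyzhenskaya--Prodi--Serrin criteria with $q<\infty$, and the swirl criterion of H.~Chen, D.~Fang and T.~Zhang \cite{CFZ}, fail for the forced system when $\nu_h=0$.
\end{remark}

Let us describe the mechanism. Every columnar vortex $u=u^\theta(r)e_\theta$ is a steady solution of ${\rm(NS_v)}$. We send along it a standing inertial wave of phase speed $c$. The wave bends the level surfaces of $\Gamma$, so that vertical diffusion moves angular momentum across cylinders. With $y=r^2$ and a slow time $n$, the averaged effect is
\begin{equation}\label{averaged}
\partial_n\Gamma=\partial_y(y^2h^2\partial_y\Gamma),\qquad
\partial_y(y^2\partial_yh)+\frac{\partial_y(\Gamma^2)}{2c^2}\,h=0,\qquad h_{|y=0}=1.
\end{equation}
The core of the vortex then shrinks exponentially in $n$. It leaves behind a layer in which $u^\theta$ is comparable to $c$, and this layer amplifies incoming waves by a factor exponentially large in $n$. We can therefore let $c$ and the wave number grow like powers of $n$, which makes the total time finite, while the force emitting the waves remains smooth. The heart of the proof is an explicit invariant region for \eqref{averaged}, in which the amplification persists (Proposition \ref{shape}).

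The averaged diffusion is a form of Taylor dispersion \cite{T}. Mean flows driven by inertial waves are discussed in the physics literature \cite{Ma,Iv}. Building a singular flow from successive layers, and taking its residual as the force, is the strategy of D.~C\'ordoba and L.~Mart\'inez-Zoroa \cite{CM}, continued in \cite{AB}. We truncate a divergent expansion at a high order, as in A.~Neishtadt's averaging theorem \cite{N}. Our invariant region borrows the comparison of slopes used for reaction-diffusion fronts in \cite{KPP}.

\section{Notation and preliminaries}

Put $y=r^2$ and $s=\log y$, so that $\partial_s=y\partial_y$. Subscripts $s,z,\vartheta$ denote derivatives. Two smooth functions $g,h$ of $(t,y,z)$, $y\ge0$, define a smooth divergence-free field by
\begin{equation}\label{field}
u^r=-\tfrac12rh_z,\qquad u^\theta=rg,\qquad u^z=w:=h+h_s.
\end{equation}
Let $Z=w_s+\frac14yh_{zz}=-\frac12r\omega^\theta$ and $D=\partial_t+w\partial_z-h_z\partial_s-\partial_z^2$. We define the residual $E(g,h)=(E_1,E_2)$ by
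\begin{equation}\label{residual}
E_1=Dg-h_zg,\qquad E_2=DZ+h_zZ+ygg_z.
\end{equation}
The field $\partial_tu+u\cdot\nabla u-\partial_z^2u$ has angular component $rE_1$, and its curl has angular component $-2E_2/r$. Note that $E_2=0$ at $y=0$. Hence, if $g$ and $h$ have compact support in $(y,z)$, then $u$ solves ${\rm(NS_v)}$ with a compactly supported pressure and the force
\begin{equation}\label{force}
f=rE_1e_\theta-\Big(\int_y^\infty\frac{E_2}{y'}\,dy'\Big)e_z.
\end{equation}
Also, $E(g,0)=0$ if $g$ depends only on $y$.

\medskip\noindent{\bf Parameters.}
To a large real number $n$, called the level, we associate
$$
N=\lceil n^4\rceil,\quad \sigma=n^{-5},\quad R=n^{10},\quad\delta=n^{-2/3},
$$
$$
M=n^{K_1},\quad\eps=n^{-K_2},\quad\kappa=n^{K_3},\quad c=M\kappa,\quad
\Delta=\frac{\eps^3M}{4(1+M^2)}.
$$
We fix $K_1$ large, then $K_2$ large in terms of $K_1$, and then any $K_3\ge10K_2$. Set $K=K_1+K_3$ and $\mu=\min\{\frac1{1200},\frac1{6K+3}\}$.

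Until Section \ref{end}, $C$ denotes an absolute constant. In particular, the exponent in $n^C$ does not depend on the $K_j$. Constants $C_k$ may depend on an order of differentiation $k$ and on the $K_j$. All estimates are asserted for $n$ above a threshold depending on $k$ and the $K_j$.

Given a large $n_0$ and $t_0=0$, define
$$
n_{i+1}=n_i+\Delta_i,\qquad t_{i+1}=t_i+(\eps_ic_i\kappa_i)^{-1},\qquad L_i=1+1/n_i,
$$
where the index $i$ means evaluation at $n_i$. Then $n_i\to\infty$. Since $t_{i+1}-t_i\asymp\Delta_in_i^{4K_2-2K_3}$, the times $t_i$ have a finite limit $T$, and
\begin{equation}\label{time}
T-t_i\asymp n_i^{1+4K_2-2K_3},\qquad \eps_ic_i\kappa_i(T-t_i)\le\eps_i^{-4},\qquad\sum_ie^{-n_i^{1/4}}<\infty.
\end{equation}

\medskip\noindent{\bf Spaces.}
Let $S_\sigma$ be the strip $|\im s|<\sigma$, which is a sector in the variable $y$. Let $\cA_\sigma$ be the algebra of holomorphic functions on $S_\sigma$ which are bounded, with each of their $y$-derivatives, on every smaller strip. These functions are smooth up to $y=0$. For $k\ge1$ and $0<d\le e^{-n^3}$, put
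$$
[v]_{\sigma'}=e^{-n^3}\sup_{S_{\sigma'}}|\partial_yv|+\sum_{q=1}^k\frac{d^q}{q!}\sup_{S_{\sigma'}}|\partial_y^qv|,
\qquad\|v\|_{\sigma'}=\sup_{S_{\sigma'}}|v|+[v]_{\sigma'}.
$$
The index $\sigma'=0$ refers to real $s$. This is an algebra norm. Because $\partial_y^q\partial_s=(\partial_s+q)\partial_y^q$, Cauchy's inequality gives
$$\|v_s\|_{\sigma'-\xi}\le(C/\xi+k)\|v\|_{\sigma'}.$$
We also use the average
$$\cJ v(y)=\int_0^1v(ty)\,dt=\int_{-\infty}^se^{s'-s}v\,ds'.$$

\begin{lemma}\label{smoothing}
Let $Pv(s)=\int_\R e^{-t^2}\frac{\sin Rt}{\pi t}\,v(s-t)\,dt$. For $\sigma/2\le\sigma'\le\sigma$,
$$
\|Pv\|_{\sigma'+1/R}\le C_kR\|v\|_{\sigma'-1/R},\qquad
\|v-Pv\|_0\le e^{-n^5/5}\|v\|_{\sigma'-1/R}.
$$
\end{lemma}

\begin{proof}
Applying $\partial_y^q$ multiplies the kernel by $e^{-qt}$. The kernel is entire, and is bounded by $CRe^{-(\re t)^2}$ for $|\im t|\le2/R$. This gives the first estimate. For the second, write $\sin Rt$ as a difference of exponentials and move the two integrals to $\im t=\pm\sigma/4$. The residue is $\partial_y^qv(s)$, and the shifted integrals carry a factor $C_k\sigma^{-1}e^{-R\sigma/4}$.
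\end{proof}

\noindent{\bf Profiles.}
To a positive function $g(y)$ and a level $n$ we associate
$$
G=\log g,\quad m=1+G_s,\quad F=\frac{yg^2}{2c^2},\quad A=2mF,\quad Q=\int_\R F\,ds,
$$
$$
\ell=\frac{m_s}m+m-1,\qquad\zeta=m-\frac12+\frac{16}{13}\sqrt F,\qquad W(s)=\exp\Big(-\delta\int_{-\infty}^sF\Big).
$$
In terms of $\Gamma=yg$, we have $m=y\Gamma'/\Gamma$ and $\ell=y\Gamma''/\Gamma'$. We shall use the identities
$$F_s=(2m-1)F,\qquad A=F+F_s,\qquad A_s=(\ell+m)A.$$

\begin{definition}
We call $g$ a profile of level $n$ if $\partial_yG\in\cA_\sigma$ and, for $s\in\R$ and $|\xi|<\sigma$,
\begin{align}
&m\ge\frac1{4\sqrt n},\qquad\ell\le\frac14-\frac1n,\qquad\zeta\le\frac8{13}-\frac1n,\tag{P1}\\
&F\le\min\{e^{7n}y,\ y^{-1/2}\},\qquad Q\ge\mu n,\tag{P2}\\
&|m(s+i\xi)-m(s)|\le1/n,\qquad|\partial_yG(s+i\xi)|\le\tfrac14e^{n^3}.\tag{P3}
\end{align}
A triple $(k,d,\sigma')$ with $\sigma/2\le\sigma'\le\sigma$ is admissible if $[G]_{\sigma'}\le1$.
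\end{definition}

The triple $(1,e^{-n^3},\sigma)$ is always admissible. The objects constructed below do not depend on the triple. The other triples only serve to estimate higher derivatives, and the thresholds on $n$ do not depend on $d$ unless a lower bound on $d$ is assumed.

Finally, $\|v\|_{\sigma',W}$ is defined like $\|v\|_{\sigma'}$, with each $|\partial_y^qv|$ divided by $W(\re s)$. Since $W\le1$ and, as we shall see, $|W_s|\le\delta W$, the product and Cauchy inequalities hold for this norm too.

\section{Proof of Theorem \ref{main}}

\subsection{A priori estimates}

Let $g$ be a profile of level $n$. Waves on this profile are governed by the operators
$$\mathsf L_\lambda h=h_{ss}+h_s+\lambda Ah=\partial_y(y^2\partial_yh)+\lambda Ah.$$
Suppose that $S\in\cA_\sigma$ vanishes at $y=0$, and that $h$ is a bounded solution of $\mathsf L_\lambda h=S$ on the real line. Then $h\in\cA_\sigma$. Indeed, the equation extends $h$ along vertical segments, and the $y$-derivatives are bounded successively by means of
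\begin{equation}\label{volterra}
\partial_yh(y)=\int_0^1t\Big(\frac Sy-\lambda\frac Ay\,h\Big)(ty)\,dt,\qquad\frac Sy=\cJ(\partial_yS).
\end{equation}
Let $h_\lambda$ be the solution of this Volterra equation with $S=0$ and $h_\lambda=1$ at $y=0$. Put
$$
\rho_\lambda=-\partial_s\log h_\lambda,\qquad\rho=\rho_1,\qquad a=h_1^2,\qquad
\cM=(\partial_s+m+1)(ma).
$$
With this notation, \eqref{averaged} reads $\partial_nG=\cM$. We have
\begin{equation}\label{riccati}
a_s=-2\rho a,\qquad\partial_s\rho_\lambda=\lambda A-\rho_\lambda+\rho_\lambda^2,\qquad\cM=a\big(m_s+m(m+1-2\rho)\big).
\end{equation}

\begin{proposition}\label{apriori}
On the real line, $m\le\frac{29}{26}$, $F<\frac14$, $A_s\le\frac32A$, $Q\le Cn$, $h_1\le W$ and
\begin{equation}\label{small}
W\le\exp(-\tfrac12\mu n^{1/3})\qquad\text{for }y\ge e^{-\mu n}.
\end{equation}
For $0\le\lambda\le1$ we have $h_\lambda>0$ and
\begin{equation}\label{rho}
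\rho_\lambda=\lambda F+\cJ(\rho_\lambda^2),\qquad\lambda F\le\rho_\lambda\le\frac\lambda2,\qquad\int_\R\rho_\lambda^2\,ds\le\lambda^2Q.
\end{equation}
In $S_\sigma$ we have $|m|\le2$, $|A|\le C$, $\re A\ge0$, $|\rho|\le\frac35$ and $\frac12|a|\le\re a\le|a|\le2$. For an admissible triple and $\sigma''\le\sigma'-\frac1{4R}$,
\begin{gather}
\|(1+y)^{1/2}F\|_{\sigma'}\le C,\qquad\|\rho\|_{\sigma'}+[\log a]_{\sigma'}\le C_k,\label{jets}\\
\|m\|_{\sigma''}+\|(1+y)^{1/2}A\|_{\sigma''}\le n^C,\qquad\|A/y\|_{\sigma''}\le e^{Cn}.\label{jets2}
\end{gather}
\end{proposition}

\begin{proof}
The bound on $\zeta$ gives $m\le\frac{29}{26}$, hence $\ell+m\le\frac32$. It also gives $F_s<0$ wherever $F=\frac14$. Since $F\to0$ as $s\to-\infty$, we get $F<\frac14$. Together with (P2), this yields $Q\le Cn$ and
\begin{equation}\label{innerQ}
\int_{-\infty}^{-\mu n}F\,ds\ge\mu n-\tfrac14\mu n-2\ge\tfrac12\mu n,
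\end{equation}
which proves \eqref{small}.

As long as $h_\lambda>0$, the Riccati equation reads $(\partial_s+1)(\rho_\lambda-\lambda F)=\rho_\lambda^2$. This is the identity in \eqref{rho}. If $\lambda>0$ and $\rho_\lambda\le\lambda/2$ on $(-\infty,s]$, it gives $\rho_\lambda(s)<\lambda/4+\lambda^2/4\le\lambda/2$. So the bound holds everywhere and $h_\lambda$ never vanishes. Integrating the identity gives $\int\rho_\lambda\le2\lambda Q$, and \eqref{rho} follows. Since $\rho\ge F$, we have $h_1\le W$.

By (P3), $m(s+i\xi)=m(s)(1+O(n^{-1/2}))$. Integrating the equations for $F$, $\rho$ and $a$ along vertical segments, we see that $\log F$, $\rho$ and $\log a$ vary by $O(\sigma)$. This gives the bounds in $S_\sigma$.

The estimate of $F$ in \eqref{jets} follows from $F=ye^{2G}/(2c^2)$, $[G]_{\sigma'}\le1$ and (P2). Next, $\rho\in\cA_\sigma$, because $h_1\in\cA_\sigma$ is bounded away from zero. For $q\ge1$,
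$$\partial_y^q\rho=\partial_y^qF+\int_0^1t^q\big(\partial_y^q(\rho^2)\big)(ty)\,dt.$$
The top-order part of the integral is at most $\frac35\sup|\partial_y^q\rho|$, so induction on $q$ bounds $\|\rho\|_{\sigma'}$. We then use $\partial_y\log a=-2\cJ(\partial_y\rho)$. Finally, \eqref{jets2} follows from Cauchy's inequality and $A/y=mg^2/c^2$.
\end{proof}

For integers $|j|,|l|\le N$ with $(j,l)\neq(0,0)$, put
$$p_{jl}=ij+l^2/M,\qquad\lambda_{jl}=-l^2/p_{jl}^2.$$
We need a right inverse of $\mathsf L_{\lambda_{jl}}$ which preserves the weight $W$. We are free to choose the boundary condition, and we choose it according to the frequency.

\begin{proposition}\label{inverse}
The operator $\mathsf L_{\lambda_{jl}}$ has a linear right inverse $\cT_{jl}$, defined on the functions $S$ with $(1+y)^{1/2}S\in\cA_\sigma$ and $S_{|y=0}=0$. It satisfies $\cT_{j,-l}=\cT_{jl}$, and $\cT_{-j,l}$ is its complex conjugate. For an admissible triple and $\sigma/4\le\sigma''\le\sigma'-\frac1{4R}$,
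$$\|\cT_{jl}S\|_{\sigma'',W}\le n^C\|(1+y)^{1/2}S\|_{\sigma'',W}.$$
Moreover $\|h_1\|_{\sigma'',W}\le C$, and there is $h_*$ such that $\mathsf L_{\lambda_{11}}h_*=0$ and $\|h_*-h_1\|_{\sigma'',W}\le n^C/M$.
\end{proposition}

\begin{proof}
Normalize the norm of $(1+y)^{1/2}S$ to be $1$. Then
$$|S|\le CW\min\{e^{n^3}|y|,\,1,\,|y|^{-1/2}\},$$
so $\int|S|W^{-1}ds\le Cn^3$ on every horizontal line. We first solve $\mathsf L_\lambda h=S$ for real $\lambda\in[-M^2,N^2]$.

\smallskip\noindent{\it The case $0\le\lambda\le1$.}
We have $\mathsf L_\lambda=(\partial_s+1-\rho_\lambda)(\partial_s+\rho_\lambda)$. On the real line, let
$$v(s)=\int_{-\infty}^se^{-\int_{s'}^s(1-\rho_\lambda)}S(s')\,ds'.$$
Since $\rho_\lambda\le\frac12$, the function $v/W$ is bounded by $Cn^3$ in $L^1\cap L^\infty$. Set
\begin{equation}\label{choice}
h(s)=\begin{cases}
\displaystyle\int_{-\infty}^se^{-\int_{s'}^s\rho_\lambda}v(s')\,ds'&\text{if }\lambda\ge\delta,\\[3mm]
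\displaystyle-\int_s^\infty e^{\int_s^{s'}\rho_\lambda}v(s')\,ds'&\text{if }\lambda<\delta.
\end{cases}
\end{equation}
In the first case $\rho_\lambda\ge\delta F$. In the second, \eqref{rho} gives $\int_s^{s'}\rho_\lambda\le\delta\int_s^{s'}F+\delta^2Q$, and $\delta^2Q\le1$. In both cases the kernel is at most $CW(s)/W(s')$. Hence $|h|+|h_s|\le Cn^3W$.

\smallskip\noindent{\it The case $1<\lambda\le N^2$.}
Take the solution of \eqref{volterra} which vanishes at $y=0$. Put $v=h+h_s$, so that $v_s=S-\lambda Ah$, and let
$$b=4\delta F,\qquad\cE=|v|^2+\lambda A|h|^2-2b\re(v\bar h).$$
By (P1), $b\le8n^{-1/6}A$ and $|b_s|\le2b$. Thus $\cE=(1+o(1))(|v|^2+\lambda A|h|^2)$ as $n\to\infty$. A direct computation gives
$$
\cE_s=-\lambda(2A-A_s-2bA)|h|^2-2b|v|^2+2(b-b_s)\re(v\bar h)+2\re\big(S(\bar v-b\bar h)\big).
$$
We use $A_s\le\frac32A$ and $6b|vh|\le b|v|^2+9b|h|^2$ to obtain
$$\cE_s\le-\tfrac14\lambda A|h|^2-b|v|^2+C|S|\sqrt\cE\le-2\delta F\cE+C|S|\sqrt\cE.$$
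Therefore $\sqrt\cE\le Cn^3W$. As $h=\cJ v$, we again get $|h|+|h_s|\le Cn^3W$.

In these two cases $\sigma\sqrt{1+\lambda}\le1$. Gronwall's lemma for $(\sqrt{1+\lambda}\,h,h_s)$ along vertical segments then gives $|h|\le n^CW$ in $S_{\sigma''}$.

\smallskip\noindent{\it The case $\lambda<0$.}
Now $h_\lambda$ is increasing and $\rho_\lambda\le0$. The second formula in \eqref{choice} defines a bounded solution, which tends to zero as $\re s\to+\infty$ on each horizontal line. Since $\re A\ge0$, Kato's inequality gives $|h|_{ss}+|h|_s\ge-|S|$ on that line. Hence $|h|_s\ge-\cJ|S|$, and $|h|\le\int_s^\infty\cJ|S|\le Cn^3W$.

\smallskip
In all cases, \eqref{volterra}, \eqref{jets2} and $W(ty)\le t^{-\delta}W(y)$ for $t\le1$ give
$$\|h\|_{\sigma'',W}\le n^C+C|\lambda|e^{-n^3+Cn}\|h\|_{\sigma'',W},$$
and the last term is absorbed. The same argument bounds $h_1$. Call $\cT^\lambda$ the inverse just constructed.

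For $j=0$ we have $\lambda_{0l}=-M^2/l^2$, which has been treated. For $j\ne0$, put $\lambda=l^2/j^2$, so that $|\lambda_{jl}-\lambda|\le CN^4/M$. For large $K_1$, \eqref{jets2} allows us to define
$$\cT_{jl}=\cT^\lambda\big(1+(\lambda_{jl}-\lambda)A\cT^\lambda\big)^{-1}$$
by a Neumann series. Finally, take $h_*=h_1-(\lambda_{11}-1)\cT_{11}(Ah_1)$.
\end{proof}

\subsection{Construction of a pulse}

We now realize one time step of \eqref{averaged} by an almost exact solution of ${\rm(NS_v)}$. Below, $C^k$ norms are taken in the variables $(t,y,z)$ on $[0,T]\times[0,1]\times\R$.

\begin{proposition}\label{pulse}
Let $g$ be a profile of level $n=n_i$. There exist smooth real functions $\gamma,H$ on $[0,T]\times[0,\infty)\times\R$, supported in $\{t\ge t_i,\ |z|\le L_i\}$, and $\bar\gamma\in\cA_\sigma$, with the following properties.
\begin{itemize}
\item[(a)] $(\gamma,H)=(\bar\gamma(y),0)$ for $t\ge t_{i+1}$ and $|z|\le L_{i+1}$.
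\item[(b)] For every admissible triple, $\|\log(1+\bar\gamma)-\Delta\cM\|_{\sigma'-1/R}\le\Delta n^C/M$.
\item[(c)] $|\gamma|+|H|+|H_s|+\kappa^{-1}|H_z|\le\eps W$. For $\kappa^{-3}\le y\le1$, the derivatives of $(\gamma,H)$ of order at most $k$ are bounded by $e^{-2n^{1/4}}$.
\item[(d)] If a triple $(k,d,\sigma')$ with $d\ge e^{-C_kn^3}$ is admissible, then
$$\|(\gamma,H)\|_{C^k}\le e^{C'_kn^3},\qquad\|E(g(1+\gamma),cH)\|_{C^k}\le e^{-n^{1/4}}.$$
\end{itemize}
\end{proposition}

\begin{proof}
{\it The equations.}
We seek $U=(\gamma,H)$ as a function of $y$, of the phases $\varphi=c\kappa t$ and $\vartheta=\kappa z$, and of the slow variables $\tau=\eps c\kappa(t-t_i)$ and $z$. By \eqref{time}, $\tau\le\eps^{-4}$. With $\partial_z$ now the slow derivative, put
$$
\cD=\partial_\vartheta+\kappa^{-1}\partial_z,\qquad\cP=\partial_\varphi+\eps\partial_\tau-M^{-1}\cD^2,
$$
$$
V=H+H_s,\qquad Y=V_s+\tfrac14\kappa^2y\cD^2H.
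$$
Substituting $(g(1+\gamma),cH)$ in \eqref{residual} gives
\begin{align*}
E_1/(c\kappa g)&=\cP\gamma-m\cD H+\big\{V\cD\gamma-(\cD H)(\gamma_s+m\gamma)\big\},\\
E_2/(c^2\kappa)&=\cP Y+2F\cD\gamma+\big\{V\cD Y-(\cD H)(Y_s-Y)+2F\gamma\cD\gamma\big\}.
\end{align*}
Let $\langle\cdot\rangle$ be the mean over both phases, and $\cP_0=\partial_\varphi-M^{-1}\partial_\vartheta^2$. We write the right-hand sides as $\cL U+\cB U+\cN(U,U)$. Here $\cN$ is the bilinear expression in braces,
$$\cL U=\big(\cP_0\gamma-mH_\vartheta,\ \cP_0V_s+2F\gamma_\vartheta\big)+\eps\partial_\tau\big\langle(\gamma,V_s)\big\rangle,$$
and $\cB$ collects the other linear terms. Every term of $\cB$ contains $\eps\partial_\tau$, $\kappa^{-1}\partial_z$ or $\kappa^2y$. Every term of $\langle\cB U\rangle$ contains one of the last two.

We solve $\cL U=(S_1,S_2)$ mode by mode. For the mode $e^{i(j\varphi+l\vartheta)}$ with $(j,l)\ne(0,0)$, and $p=p_{jl}$, take
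$$H=\cT_{jl}\Big(\frac{S_2}p-\frac{2ilFS_1}{p^2}\Big),\qquad\gamma=\frac{S_1+ilmH}p.$$
For the mean mode, take $\gamma=\eps^{-1}\int_0^\tau S_1$ and $H=\eps^{-1}\cT_{10}\int_0^\tau S_2$. This defines a right inverse $\cL^{-1}$ which preserves real functions.

To make $S_2$ decay at infinity we use $\chi=\exp(-(\kappa^3y)^{\lceil n\rceil})$. As $n\sigma$ is small,
$$\|(1+y)^{1/2}\chi\|_\sigma\le C,\qquad\|(1+y)^{1/2}\kappa^2y\chi\|_\sigma\le C/\kappa.$$
We write $\tilde\chi(S_1,S_2)=(S_1,\chi S_2)$.

\smallskip\noindent{\it The expansion.}
Fix a function $\chi_0$ of Gevrey class $2$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Let
$$e(\tau)=\frac{\chi_0'(\tau)}{\|\chi_0'\|_{L^2}},\qquad\hat e(z)=\chi_0\Big(\frac{L_i-|z|}{L_i-L_{i+1}}\Big).$$
The first term is the standing wave
$$U_1=\eps^2e\,\hat e\,\Big(m\re\big(p_{11}^{-1}h_*e^{i\varphi}\big)\cos\vartheta,\ \re\big(h_*e^{i\varphi}\big)\sin\vartheta\Big),$$
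written for real $s$ and continued analytically. It satisfies $\cL U_1=0$. For $2\le\nu\le N$, put
$$U_\nu=-\cL^{-1}\tilde\chi\Big(\cB U_{\nu-1}+\sum_{\nu'+\nu''=\nu}\cN(U_{\nu'},U_{\nu''})\Big),\qquad U=\sum_{\nu=1}^NU_\nu.$$
The second components of the sources vanish at $y=0$, as required. By induction, $U_\nu$ is a trigonometric polynomial with $|j|,|l|\le\nu$. It vanishes for $\tau\le0$ and for $|z|\ge L_i$, and its nonconstant modes vanish for $\tau\ge1$.

For $|z|\le L_{i+1}$, nothing depends on the slow variable $z$. There the recursion preserves the property that $\gamma$ is even and $H$ is odd in $\vartheta$, so $\langle H\rangle=0$. The sources also vanish there for $\tau\ge1$. This proves (a).

\smallskip\noindent{\it Estimates.}
Let $\sigma_\nu=\sigma'-\frac{N+\nu}{4NR}$, $\Lambda_1=CN$ and $\Lambda_2=CN/(L_i-L_{i+1})$. For $1\le\nu\le N+1$, define
$$
\tn U_\nu=\sum_{j,l}\ \sum_{b_1+b_2\le8N-4\nu}\frac{\sup_{\tau,z}\|\partial_\tau^{b_1}\partial_z^{b_2}U^{jl}\|_{\sigma_\nu,W}}{\Lambda_1^{b_1}\Lambda_2^{b_2}\,b_1!\,b_2!},
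$$
where the $U^{jl}$ are the Fourier coefficients. These are algebra norms, and they decrease with $\nu$. The Gevrey bounds on $\chi_0$ give $\tn{U_1}_1\le n^C\eps^2$.

The operators $\cB$ and $\cN$ involve at most four slow derivatives. In passing from the index $\nu$ to $\nu+1$, each of $\partial_s,\partial_\varphi,\partial_\vartheta,\partial_\tau$ costs a factor $n^C$, while $\partial_z$ costs $n^C/\Delta\le\eps^{-4}$. Since $\kappa\ge\eps^{-10}$, both $\kappa^{-1}\partial_z$ and $\kappa^2y\chi$ cost at most $\eps^6$.

By Proposition \ref{inverse}, $\cL^{-1}$ costs $(nM)^C$ on nonconstant modes. On the mean mode it costs $n^C\eps^{-1}$ if the source is supported in $0\le\tau\le1$, and $n^C\eps^{-5}$ otherwise. The only mean sources not supported in $0\le\tau\le1$ are $\langle\cB U\rangle$ and $\cN(\langle U\rangle,\langle U'\rangle)$. Both carry a factor $\eps^6$, the latter because every term of $\cN$ contains $\cD$. So, with $B=(nM)^C$,
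$$
\tn{\cL^{-1}\tilde\chi\cB U}_{\nu+1}\le B\eps\tn U_\nu,\qquad
\tn{\cL^{-1}\tilde\chi\cN(U,U')}_{\nu+1}\le B\eps^{-1}\tn U_\nu\tn{U'}_\nu.
$$
As $\sum_{\nu'+\nu''=\nu}(\nu'\nu'')^{-2}\le C\nu^{-2}$, induction gives
\begin{equation}\label{series}
\tn{U_\nu}_\nu\le B\eps^2(CB^2\eps)^{\nu-1}\nu^{-2}.
\end{equation}
We choose $K_2$ so large that $B^6M^2\eps\le1$. Then (c) follows from \eqref{series}, \eqref{small} and Cauchy's inequality.

\smallskip\noindent{\it The mean effect.}
For $|z|\le L_{i+1}$ and $U_1=(\gamma_1,H_1)$, an integration by parts in $\vartheta$ shows that the first component of $-\langle\cN(U_1,U_1)\rangle$ is
$$
(\partial_s+m+1)\langle\gamma_1\partial_\vartheta H_1\rangle=\tfrac14\eps^4e(\tau)^2\re(p_{11}^{-1})\,(\partial_s+m+1)(m|h_*|^2).
$$
Since $\re p_{11}^{-1}=M/(1+M^2)$ and $\langle\cB U_1\rangle=0$, the contribution of $U_2$ to $\bar\gamma$ is $\Delta(\partial_s+m+1)(m|h_*|^2)$. By Proposition \ref{inverse}, its analytic continuation differs from $\Delta\cM$ by at most $\Delta n^C/M$ in norm. The terms $\nu\ge3$ contribute at most $CB^5\eps^4\le\Delta/M$. Taking the logarithm adds an error $\Delta^2n^C$. This proves (b).

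\smallskip\noindent{\it The residual.}
By construction, $\cL U+\cB U+\cN(U,U)$ equals
$$
\tilde\chi\Big(\cB U_N+\sum_{\nu'+\nu''>N}\cN(U_{\nu'},U_{\nu''})\Big)+(1-\tilde\chi)\big(\cB U+\cN(U,U)\big).
$$
By \eqref{series}, the first term has norm $\tn\cdot_{N+1}$ at most $e^{-n^4}$. Passing to $k$ derivatives in $(t,y,z)$, and multiplying by $c\kappa g$ or $c^2\kappa$, costs at most $e^{C'_kn^3}$. The same remark bounds $\|U\|_{C^k}$.

The second term occurs only in $E_2$. There we estimate $y$-derivatives by Cauchy's inequality in $s$, at the cost of $n^C/y$ each. If $\kappa^3y\le\frac12$, the bound $|1-\chi|\le2|\kappa^3y|^n$ gives derivatives of size $n^{C_k}2^{-n}$. If $\kappa^3y\ge\frac12$, then \eqref{small} gives $n^{C_k}\exp(-\frac12\mu n^{1/3})$. This proves (d).
\end{proof}

\subsection{Propagation of the shape of the profile}

The function $g(1+\bar\gamma)$ is controlled only in a narrower strip than $g$, so we cannot use it as the next profile. We restore the strip by a negligible change. The sign $+$ refers to the level $n^+=n+\Delta$.

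On the real line, $a$ lies between two positive constants. So there is a unique bounded solution of
\begin{equation}\label{implicit}
\psi-\Delta a\psi_{ss}=\Delta\cM,
\end{equation}
and the equation extends it holomorphically to $S_\sigma$. For a small $y_0>0$, put
$$\Phi=\psi+P\big(\log(1+\bar\gamma)-\psi\big),\qquad G^+(y)=G(y)+\Phi(y+y_0),\qquad g^+=e^{G^+}.$$

\begin{lemma}\label{step}
One can choose $y_0$ so that $\partial_yG^+\in\cA_{\sigma^+}$ and, for every admissible triple,
\begin{align}
\|\psi-\Delta\cM\|_{\sigma'-1/R}&\le\Delta^2n^C,\label{step1}\\
\|\partial_s^j(G^+-G-\psi)\|_{\min(\sigma',\sigma^+)}&\le\Delta n^C/M\qquad(j=0,1,2),\label{step2}\\
\|G^+-G-\log(1+\bar\gamma)\|_0&\le e^{-n^5/6}.\label{step3}
\end{align}
\end{lemma}

\begin{proof}
Let $q\le2n$, and suppose that $v=O(e^{q|s|})$ solves $v-\Delta a(\partial_s+q)^2v=S$ on a horizontal line. Since $\re a\ge|a|/2$, Kato's inequality gives
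$$|v|-2\Delta|a|(\partial_s+q)^2|v|\le2|S|.$$
Compare $|v|$ with $4\sup|S|+\epsilon\cosh((q+1)\re s)$ and let $\epsilon\to0$. As $\Delta n^2$ is small, we get $\sup|v|\le4\sup|S|$.

The function $X=\psi-\Delta\cM$ satisfies $X/a-\Delta X_{ss}=\Delta^2\cM_{ss}$. Hence $v=\partial_y^qX$ solves the equation above with
$$S=\Delta^2a\,\partial_y^q\cM_{ss}-\sum_{q'<q}\binom q{q'}a\,\partial_y^{q-q'}(a^{-1})\,\partial_y^{q'}X.$$
By induction on $q$, the $y$-derivatives of $\psi$ of order at most $2n$ are bounded on every strip smaller than $S_\sigma$. With \eqref{jets}, the same induction gives \eqref{step1}.

Lemma \ref{smoothing} and Proposition \ref{pulse}(b) now give \eqref{step2} and \eqref{step3} with $\Phi$ in place of $G^+-G$. Translation by $y_0$ maps each sector into itself, and makes all the $y$-derivatives of $\Phi$ bounded, by Cauchy's inequality. For $j\le2$ and $q\le n$, it changes $\partial_s^j\partial_y^q\Phi$ by $O(y_0)$ on $S_{\sigma^+}$. We choose $y_0$ so that these changes are below $e^{-n^5}$.
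\end{proof}

We start from
$$g_0(y)=\frac{\sqrt2\,c_0}{20}\,(y+e^{-n_0})^{-1/2}(1+y)^{-1/4}.$$
Here $m$ decreases from $1$ to $\frac14$, so $\ell\le0$. Moreover $\sqrt F\le\frac1{20}$, $F\le y^{-1/2}/400$ and $Q\ge n_0/1200$. On $S_\sigma$ we have $|m_s|\le C$ and $|\partial_yG|\le e^{n_0}$. Thus $g_0$ is a profile of level $n_0$. We define $g_{i+1}=g_i^+$.

\begin{proposition}\label{shape}
Suppose that $g_0,\dots,g_i$ are profiles of levels $n_0,\dots,n_i$. Then $g_{i+1}$ satisfies {\rm(P1)} and {\rm(P2)} at level $n_{i+1}$. Moreover,
\begin{equation}\label{frozen}
g_{i+1}(y)\le2g_j(y)\qquad\text{for }j\le i\text{ and }y\ge e^{-\mu n_j}.
\end{equation}
\end{proposition}

The key is the following inequality, whose proof we postpone.

\begin{lemma}\label{algebra}
There is $\eta_0>0$ with the following property. Let $0\le F\le\frac14$, $F\le\rho\le\frac12$ and $m=\frac12+\alpha$, with $|\alpha+\frac{16}{13}\sqrt F-\frac8{13}|\le\eta_0$. Then
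$$\Psi_\zeta:=\tfrac{16}{13}\sqrt F\,\big(\tfrac34-2\alpha^2-\rho(1-2\alpha)\big)-2m(2mF+m\rho-\rho^2)\le0.$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{shape}]
We drop the index $i$ and work on the real line. By \eqref{step1} and \eqref{step2},
\begin{equation}\label{euler}
G^+=G+\Delta\big(\cM+O(n^C/M)\big),
\end{equation}
and this may be differentiated twice in $s$. Since $c^+>c$, it follows that each $X\in\{-m,\ell,\zeta\}$ satisfies $X^+\le X+\Delta(\dot X+n^{-4})$ for large $K_1$, where
$$\dot m=\cM_s,\qquad\dot\ell=(\cM_s/m+\cM)_s,\qquad\dot\zeta=\cM_s+\tfrac{16}{13}\sqrt F\,\cM.$$
From \eqref{riccati} we compute
\begin{align*}
\cM_s&=a\big(m_{ss}+(2m+1-4\rho)m_s-2m(2mF+m\rho-\rho^2)\big),\\
\cM_s/m+\cM&=a\big(\ell_s+\ell^2+(3-4\rho)\ell+2(1-\rho)^2-2A\big).
\end{align*}
For $\zeta$ we put $\alpha=m-\frac12$ and substitute
$$m_s=\zeta_s-\tfrac{16}{13}\alpha\sqrt F,\qquad m_{ss}=\zeta_{ss}-\tfrac{16}{13}(\alpha^2+m_s)\sqrt F.$$
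In each case we find $\dot X=a(X_{ss}+b_XX_s+\Psi_X)$. Here $|b_X|$, $|\Psi_X|$ and $\|X\|_{C^3(\R)}$ are at most $n^C$, the function $\Psi_\zeta$ is that of Lemma \ref{algebra}, and
\begin{align*}
\Psi_{-m}&=2m(2mF+m\rho-\rho^2)\le2m\rho(3m-\rho)\le\tfrac92m^3,\\
\Psi_\ell&=-A(6\ell+4-8\rho+2m)-2\rho\ell(\ell+1-2\rho).
\end{align*}

Where $X<\sup X-\Delta^{1/2}$, we have $X^+\le\sup X$. At the other points, Taylor's formula with step $\Delta^{1/6}$ gives $|X_s|\le n^C\Delta^{1/6}$ and $X_{ss}\le n^C\Delta^{1/6}$. Since $0<a\le1$, we obtain for large $K_2$
\begin{equation}\label{max}
\sup X^+\le\sup X+\Delta\Big(n^{-3}+\sup_{\{X\ge\sup X-\Delta^{1/2}\}}\max(\Psi_X,0)\Big).
\end{equation}

For $X=-m$ this gives $\inf m^+\ge\inf m-\Delta(5(\inf m)^3+n^{-3})$. Since $\frac5{64}<\frac18$, the bound $m\ge1/(4\sqrt n)$ passes to level $n^+$.

If $\sup\ell\le\frac18$, the required bound on $\ell^+$ is immediate. Otherwise $\ell\ge0$ on the set in \eqref{max}, and there $\Psi_\ell\le0$ because $\rho\le\frac12$. We conclude with $\Delta n^{-3}\le1/n-1/n^+$. The argument for $\zeta$ is the same, using Lemma \ref{algebra} when $\sup\zeta\ge\frac8{13}-\frac12\eta_0$. This proves (P1).

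Next, $\cM=am(\ell+2-2\rho)\le\frac{13}5a$. Hence $G^+-G\le3\Delta$, which propagates $F\le e^{7n}y$. For $y\ge e^{-\mu n}$, the bounds $a\le W^2$ and \eqref{small} give $G^+-G\le\Delta n^{-2}$. Summing yields \eqref{frozen}. Taking $j=0$ there, we get $F^+\le y^{-1/2}$ for $y\ge1$. For $y\le1$ this follows from $F^+\le e^{6\Delta}/4$.

It remains to bound $Q^+$ from below. Integrating by parts and using $\mathsf L_1h_1=0$,
$$
2\int F\cM\,ds=\int(2-m)Aa\,ds,\qquad
\int Aa\,ds=-\int h_1(\partial_s^2h_1+\partial_sh_1)\,ds\ge\frac{1-a(+\infty)}2.
$$
As $m\le\frac{29}{26}$ and $a(+\infty)$ is small, $2\int F\cM\ge\frac25$. Since $c=n^K$, \eqref{euler} gives
$$Q^+\ge(1-2K\Delta/n)Q+\Delta/3\ge\mu n+\Delta(\tfrac13-2K\mu)\ge\mu n^+.\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{algebra}]
Put $\alpha_0=\frac8{13}$ and $t=2\sqrt F\in[0,1]$. Since $\Psi_\zeta$ is convex in $\rho$, it suffices to treat $\rho=F$ and $\rho=\frac12$. By compactness, it is enough to show that the polynomials $t^{-1}\Psi_\zeta|_{\rho=F}$ and $\Psi_\zeta|_{\rho=1/2}$ are strictly negative when $\alpha=\alpha_0(1-t)$.

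The first polynomial equals
$$
\Big(\frac{3\alpha_0}4-\frac{\alpha_0t^2}4-\frac{3t}8+\frac{t^3}{16}\Big)
+\alpha t\Big(\frac{\alpha_0t}2+\frac{t^2}8-\frac32\Big)-\alpha^2\Big(2\alpha_0+\frac{3t}2\Big).
$$
Use $t^3\le t^2$ in the first term. Bound the second by $-\alpha t$ and the third by $-2\alpha_0\alpha^2$. The result is
$$
\Big(\frac{\alpha_0}2-\frac5{16}\Big)t^2+\Big(\frac{\alpha_0}2-\frac38\Big)t(1-t)+\alpha_0\Big(\frac34-2\alpha_0^2\Big)(1-t)^2.
$$
All three coefficients are negative, because $\sqrt{3/8}<\frac8{13}<\frac58$.

The second polynomial equals
$$\alpha_0t(\tfrac14+\alpha-2\alpha^2)-m^2t^2-m\alpha\le\tfrac3{13}t-\tfrac14(t^2+1-t)<0.\qedhere$$
\end{proof}

\subsection{Propagation of regularity}

\begin{proposition}\label{regularity}
If $n_0$ is large, every $g_i$ is a profile of level $n_i$. Let $\sigma^{(k)}=(\frac12+2^{-k})\sigma$. For each $k\ge1$ there is $C_k$ such that $(k,e^{-C_kn_i^3},\sigma_i^{(k)})$ is admissible for $g_i$ for all large $i$.
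\end{proposition}

\begin{proof}
Integrals are taken on horizontal lines, with the weight $\varpi=1/\cosh(\re s-s_0)$. Put
$$
I_0=\sup\int|m_s|^2\varpi,\qquad I_k=\sup\int\big(|\partial_y^kG|^2+|\partial_s\partial_y^kG|^2\big)\varpi\quad(k\ge1).
$$
The suprema run over $s_0\in\R$ and over the lines in $S_\sigma$ and in $S_{\sigma^{(k)}}$, respectively. Let $\tilde G=G+\psi$, $\tilde m=m+\psi_s$ and $\Theta=m(m+1-2\rho)$. Then \eqref{implicit} reads
\begin{equation}\label{scheme}
\tilde G-G=\Delta a(\tilde G_{ss}+\Theta).
\end{equation}
We assume that $g$ is a profile, and estimate $I_0^+$ and $I_k^+$.

\smallskip\noindent{\it Estimate of $I_0$.}
Let $v=\tilde m_s$ and $v_0=m_s$. Then $v-v_0=\Delta\partial_s^2(a(v+\Theta))$. By Proposition \ref{apriori}, $|\Theta|\le C$, $|\Theta_s|\le C(1+|v_0|)$ and $|a_s|\le C|a|$. Multiply by $\bar v\varpi$, integrate by parts and use $\re a\ge|a|/2$. We get
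$$
\int\big(|v|^2-|v_0|^2+|v-v_0|^2\big)\varpi+\frac\Delta2\int|a||v_s|^2\varpi
\le C\Delta\int|a|\big(|v|^2+|v-v_0|^2+1\big)\varpi.
$$
Another integration by parts gives
$$\int|a||v|^2\varpi\le C\int|a||\tilde m|(|v_s|+|v|)\varpi,$$
and \eqref{scheme} gives $|\tilde m|\le3+C\Delta(|v_s|+|v|+|v-v_0|)$. By Young's inequality, the right-hand side of the energy estimate is therefore absorbed, up to $C\Delta$. Thus
\begin{equation}\label{I0}
\int|\tilde m_s|^2\varpi\le I_0+C\Delta.
\end{equation}
With \eqref{step2}, this propagates a bound $I_0\le C_0n$, for a suitable absolute constant $C_0$.

The mean value inequality on discs turns such a bound into $|m_s(s+i\xi)|^2\le Cn/(\sigma-|\xi|)$. Integrating in $\xi$,
$$|m(s+i\xi)-m(s)|\le C\sqrt{n\sigma}\le1/n.$$
Applied at level $n^+$, this is the first half of (P3).

\smallskip\noindent{\it Estimate of $I_k$.}
Suppose that $d$ is so small that $(k,d,\sigma^{(k)})$ is admissible, $d^{2k}I_k\le1$, and
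\begin{equation}\label{lower}
d^q\big(|\partial_s^j\partial_y^qG|+|\partial_s^j\partial_y^q\psi|\big)\le1\quad\text{on }S_{\sigma^{(k)}},\quad\text{for }1\le q<k,\ j\le2.
\end{equation}
Let $v=d^k\partial_y^k\tilde G$ and $v_0=d^k\partial_y^kG$. Differentiating \eqref{scheme} and using \eqref{jets},
$$v-v_0=\Delta a\big((\partial_s+k)^2v+S\big),\qquad|S|\le C_k\big(1+|\partial_sv_0|+|\tilde m_s|\big).$$
By \eqref{I0}, $\int|S|^2\varpi\le C_kn$. Multiply by $\bar v\varpi-(\bar v_s\varpi)_s$ and integrate. All terms containing $v_{ss}$ are absorbed by $\Delta\int\re a\,|v_{ss}|^2\varpi$, and
$$\int(|v|^2+|v_s|^2)\varpi\le d^{2k}I_k+C_k\Delta\int(|v|^2+|v_s|^2+|S|^2)\varpi.$$
Taking \eqref{step2} into account, we obtain
\begin{equation}\label{Ik}
I_k^+\le I_k+C_k\Delta\,n\,d^{-2k}.
\end{equation}

For $k=1$, condition \eqref{lower} is empty and $\sigma^{(1)}=\sigma$. We take $d=e^{-n^3}$. Then \eqref{Ik} propagates the bound $I_1\le n^{-1/2}e^{2n^3}$, which holds for $g_0$. By Sobolev's inequality, this bound implies the second half of (P3). Together with Proposition \ref{shape}, this closes the induction on $i$: every $g_i$ is a profile. Only $k=1$ has been used, so $n_0$ can now be fixed.

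For $k\ge2$ we argue by induction on $k$. By the result for $k-1$, \eqref{step1} and Cauchy's inequality, the conditions on $d$ hold for all large $i$ with
$$d^{-2k}=C_k\big(I_k+e^{C_kn^3}\big).$$
Each $I_k$ is finite, because $\sigma^{(k)}<\sigma$. The threshold on $n$ in \eqref{Ik} does not depend on $d$. So the discrete Gronwall lemma gives $I_k\le e^{C_k'n^3}$ for large $i$, and the proposition follows.
\end{proof}

\subsection{End of the proof}\label{end}

Constants may now depend on all the parameters fixed above. Let $\gamma^i,H^i,\bar\gamma^i$ be given by Proposition \ref{pulse} for $g_i$. With the variable $\tau$ and the cutoff $\hat e$ of that pulse, put
$$\hat\gamma^i=\gamma^i+\chi_0(\tau)\,\hat e(z)\Big(\frac{g_{i+1}}{g_i}-1-\bar\gamma^i\Big).$$
By \eqref{step3} and Proposition \ref{regularity}, the added term has $C^k$ norm at most $e^{-n_i^5/7}$ for large $i$. Proposition \ref{pulse}(d) therefore gives, for every $k$ and all large $i$,
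\begin{equation}\label{flat}
\|E(g_i(1+\hat\gamma^i),c_iH^i)\|_{C^k}\le2e^{-n_i^{1/4}}.
\end{equation}
Define
$$g=g_0+\sum_ig_i\hat\gamma^i,\qquad h=\sum_ic_iH^i.$$
These sums are locally finite for $t<T$, and also for $|z|>1$.

By Proposition \ref{pulse}(a) and induction, the sums taken over the indices less than $i$ equal $(g_i,0)$ on $\{t\ge t_i,\ |z|\le L_i\}$. This set contains the support of the $i$-th terms. Since $E$ is a differential operator and $E(g_i,0)=0$, it follows that
$$E(g,h)=\sum_iE(g_i(1+\hat\gamma^i),c_iH^i).$$
By \eqref{flat} and \eqref{time}, $E(g,h)$ is smooth on $[0,T]\times[0,1]\times\R$. By Proposition \ref{pulse}(c) and \eqref{frozen}, the series for $g$ and $h$ converge with all their derivatives where $y$ is bounded away from zero. So $g$ and $h$ are smooth up to $t=T$ outside $\Sigma$.

Multiply $g$ and $h$ by a smooth cutoff in $(t,y,z)$ with values in $[0,1]$. We take it equal to $1$ near $\{T\}\times\Sigma$, and supported in $\{t>0,\ r<r_0,\ |z|<2\}$, where $r_0\le\min(\eta,1)$. The new residual is smooth up to $t=T$: it is unchanged near $\{T\}\times\Sigma$, and elsewhere the functions themselves are smooth. We extend $E_1$ and $E_2/y$ smoothly beyond $T$, with compact support. Then \eqref{field} and \eqref{force} define a solution of ${\rm(NS_v)}$ with $u_0=0$ and an axisymmetric force $f\in C_c^\infty((0,\infty)\times\R^3)$.

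It remains to check the bounds. Let $t\in[t_i,t_{i+1}]$. At each point, the pair $(g,h)$ before the cutoff equals either $(g_0,0)$ or $(g_j(1+\hat\gamma^j),c_jH^j)$ for some $j\le i$. We have $rg_j=c_j\sqrt{2F_j}\le c_j$. Hence Proposition \ref{pulse}(c) and \eqref{small} give $|u|\le Cc_j\le Cc_i$.

Conversely, by \eqref{innerQ} and $F_i\le e^{7n_i}y$, there is $y_i\le e^{-\mu n_i}$ with $F_i(y_i)\ge\mu/20$. For large $i$, this gives $u^\theta\ge C^{-1}c_i$ at $r=\sqrt{y_i}$ for all $|z|\le1$. This proves (ii). By \eqref{time}, $c_i\asymp(T-t)^{-\beta}$ with
$$\beta=\frac{K_1+K_3}{2K_3-4K_2-1}.$$
This number lies in $(\frac12,\frac12+\eta)$ if $K_3$ is large, which proves (i).

Finally, fix $y\in(0,1]$ and let $j(y)$ be the first index with $e^{-\mu n_j}\le y$. For $j\le j(y)$ we use $|u|\le Cc_j$. For $j>j(y)$, the components $u^r$ and $u^z$ are bounded by \eqref{small}, and $g_j\le2g_{j(y)}$ by \eqref{frozen}. Therefore
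$$|u|\le Cc_{j(y)}\le C(1+|\log r|)^K.$$
For $u^\theta$, the constant does not depend on the cutoff. Taking $r_0$ small gives $|ru^\theta|\le\eta$. This proves (iii) and the theorem. \hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{AGK} H.~Abidi, G.~Gui, X.~Ke, Low regularity global well-posedness of axisymmetric MHD equations with vertical dissipation and magnetic diffusion, arXiv:2310.06432.
\bibitem{AP} H.~Abidi, M.~Paicu, Existence et unicit\'e globale pour le syst\`eme de Navier-Stokes axisym\'etrique anisotrope, arXiv:0906.4473.
\bibitem{AB} L.~Alp\"oge, T.~Buckmaster, preprint on blow-up for the three-dimensional Euler equations with smooth forcing, 2026.
\bibitem{CW} C.~Cao, J.~Wu, Global regularity for the two-dimensional anisotropic Boussinesq equations with vertical dissipation, Arch. Ration. Mech. Anal. 208 (2013).
\bibitem{CDGG} J.-Y.~Chemin, B.~Desjardins, I.~Gallagher, E.~Grenier, Fluids with anisotropic viscosity, M2AN Math. Model. Numer. Anal. 34 (2000).
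\bibitem{CFZ} H.~Chen, D.~Fang, T.~Zhang, Regularity of 3D axisymmetric Navier-Stokes equations, Discrete Contin. Dyn. Syst. 37 (2017).
\bibitem{CH} J.~Chen, T.~Y.~Hou, Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data, arXiv:2210.07191.
\bibitem{CIV} P.~Constantin, M.~Ignatova, V.~Vicol, Regularity of asymptotically axisymmetric solutions to the 3D Navier-Stokes equations with analytic forcing, arXiv:2609.20803.
\bibitem{CM} D.~C\'ordoba, L.~Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform $C^{1,\frac12-\epsilon}\cap L^2$ force, preprint, 2023.
\bibitem{FK} H.~Fujita, T.~Kato, On the Navier-Stokes initial value problem I, Arch. Ration. Mech. Anal. 16 (1964).
\bibitem{Iv} N.~Ivchenko, S.~Vergeles, D.~Tumachev, S.~Filatov, Maintenance of a columnar vortex by inertial waves in rotational turbulence, arXiv:2609.06158.
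\bibitem{JYZ} Q.~Jiu, H.~Yu, X.~Zheng, Global well-posedness for axisymmetric MHD system with only vertical viscosity, arXiv:1507.02468.
\bibitem{KPP} A.~Kolmogorov, I.~Petrovsky, N.~Piskunov, \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique, Bull. Univ. Moscou A 1 (1937).
\bibitem{La} O.~Ladyzhenskaya, Unique solvability in the large of the three-dimensional Cauchy problem for the Navier-Stokes equations in the presence of axial symmetry, Zap. Nauchn. Sem. LOMI 7 (1968).
\bibitem{LR} Z.~Lei, X.~Ren, A simplified proof of finite-time blowup of Navier-Stokes with smooth forcing, arXiv:2611.41379.
\bibitem{L} J.~Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934).
\bibitem{Ma} L.~Maas, Wave focusing and ensuing mean flow due to symmetry breaking in rotating fluids, J. Fluid Mech. 437 (2001).
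\bibitem{N} A.~Neishtadt, The separation of motions in systems with rapidly rotating phase, J. Appl. Math. Mech. 48 (1984).
\bibitem{OAI} OpenAI, Finite time blowup for Navier-Stokes, manuscript, September 2026.
\bibitem{P} M.~Paicu, \'Equation anisotrope de Navier-Stokes dans des espaces critiques, Rev. Mat. Iberoam. 21 (2005).
\bibitem{SWZ} F.~Shao, D.~Wei, Z.~Zhang, Finite-time blow-up for axisymmetric Euler equations with swirl, arXiv:2612.10322.
\bibitem{T} G.~I.~Taylor, Dispersion of soluble matter in solvent flowing slowly through a tube, Proc. Roy. Soc. London A 219 (1953).
\bibitem{UY} M.~Ukhovskii, V.~Yudovich, Axially symmetric flows of ideal and viscous fluids filling the whole space, J. Appl. Math. Mech. 32 (1968).
\end{thebibliography}

\end{document}
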